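\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}[definition]{Assumption}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\CN}{\mathcal N}
\newcommand{\CM}{\mathcal M}
\newcommand{\CE}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\CH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\tP}{\widetilde P}
\newcommand{\tL}{\widetilde L}
\newcommand{\TV}[1]{\|#1\|_{TV}}

\title{Convergence of rapidly stirred particle systems\\ to a unique coexistence state}
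\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study finite range particle systems on $\Z^d$ in which neighbouring sites also exchange their states at a large rate. We suppose that the associated reaction-diffusion equation has a linearly stable equilibrium which spreads from a bounded region. Under an irreducibility condition, automatic when sites change one at a time, we prove that for every large enough stirring rate there is exactly one stationary distribution in which all states coexist. No monotonicity is needed. For the sexual reproduction model we obtain a complete convergence theorem, which solves Problem~4 of Durrett's Wald lecture. The proof treats a change at one site as a mutant in a resident population. We first show by an entropy argument that stirring hides local perturbations. We next show that the resident population is close to equilibrium along most of the path of the mutant. The influence of the mutant then follows the linearized equation and decays exponentially.
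\end{abstract}

\section{Introduction}

Whether several species can share a habitat is a basic question of spatial ecology, and interacting particle systems are a standard setting for it \cite{Dur09}. One of the most productive approaches adds rapid stirring to the dynamics. The densities are then governed by a reaction-diffusion equation \cite{DFL}. Durrett and Neuhauser \cite{DN} combined this limit with a block construction to produce nontrivial stationary distributions at a fixed, large stirring rate. Their method has been applied to sexual reproduction, predation, epidemics and many other models \cite{DN,Dur95,Dur02}.

The block construction gives existence only. Uniqueness has been obtained in special situations: certain long range models \cite{DM,Dur92}, cancellative perturbations of the voter model \cite{CP}, and a discrete time logistic branching walk for which a direct coupling contracts \cite{BD}. With rapid stirring, the closest work we know is \cite{BPSV}, which proves ergodicity for a one-dimensional Glauber--Kawasaki process. In his survey, Durrett asks for general methods, and proposes as a test case to prove that the rapidly stirred sexual reproduction model has a unique nontrivial stationary distribution when $\beta>4.5$ \cite[Problem~4]{Dur09}. We know of no earlier solution. We solve this problem in every dimension, as a special case of a theorem which allows any number of species and assumes neither attractiveness nor duality.

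Our argument resembles the analysis of a rare mutant in a spatial population by Leman \cite{Lem}, which builds on \cite{Cha}. There, the resident population stays near a stable profile for so long that the mutant sees a fixed environment, and the fate of the mutant is decided by the principal eigenvalue of a linear operator. We apply this language to the difference between two copies of a process. The mutant is a change of the initial state at one site, and linear stability of the equilibrium plays the part of a negative invasion fitness.

\medskip
The model is the following. Let $S$ be a finite set of states and let $\CN\subset\Z^d$ be finite, with $0\in\CN$. The process $(\eta_t)_{t\ge0}$ takes values in $S^{\Z^d}$ and has two kinds of transitions.
\begin{itemize}[noitemsep]
\item \emph{Stirring.} The states at the two ends of each nearest neighbour edge are exchanged at rate $\eps^{-2}$.
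\item \emph{Reactions.} In each window $z+\CN$, the current pattern $\sigma\in S^{\CN}$ is replaced by $\sigma'$ at rate $c(\sigma,\sigma')\ge0$. These rates do not depend on $\eps$.
\end{itemize}
We call such a process a \emph{stirred system}, and write $L$ and $P_t$ for its generator and semigroup. It is built from independent Poisson processes. Edges carry stirring marks at rate $\eps^{-2}$. Windows carry reaction marks at a constant rate, each with a uniform variable which decides the outcome. A path that crosses every stirring mark it meets is a \emph{stirring line}.

\medskip\noindent\textbf{Notation}
\begin{itemize}[noitemsep]
\item $(\be_a)_{a\in S}$ is the canonical basis of $\R^S$, $\Sigma$ is the simplex of probability vectors, and $V=\{v\in\R^S:\sum_av_a=0\}$.
\item $\bn(\sigma)=\sum_y\be_{\sigma(y)}$ counts the states of a finite pattern $\sigma$.
\item $\theta_x\eta=\eta(x+\cdot)$, and $\eta^e$ is $\eta$ after an exchange across the edge $e$.
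\item A function $\psi$ is local if it depends on finitely many sites. Its mean under the product measure with marginal $u\in\Sigma$ is $\bar\psi(u)$.
\item $\langle\eta,\varphi\rangle=\eps^d\sum_x\varphi(\eps x)\be_{\eta(x)}$ for $\varphi:\R^d\to\R$.
\item $q_t$ is the semigroup of the random walk with rate one per edge.
\item $\TV{\mu-\mu'}=\sup_B|\mu(B)-\mu'(B)|$.
\item Constants $C$, $C_T$ may change from line to line. They do not depend on $\eps$ unless this is stated.
\end{itemize}

\section{Main theorem}

Set $D(\sigma)=\sum_{\sigma'}c(\sigma,\sigma')(\bn(\sigma')-\bn(\sigma))\in V$ and $f=\bar D$. The macroscopic equation is
\begin{equation}\label{pde}
\partial_tu=\Delta u+f(u),\qquad u(t,x)\in\Sigma,\quad x\in\R^d.
\end{equation}
It has a unique bounded weak solution for each measurable initial datum with values in $\Sigma$, and this solution is smooth for $t>0$. A reaction can only remove a state which is present, so $f_a(u)\ge-Cu_a$ and
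\begin{equation}\label{pos}
u_a(t)\ge e^{-Ct}e^{t\Delta}u_a(0).
\end{equation}

\begin{assumption}\label{ass}
\leavevmode
\begin{enumerate}[label=(A\arabic*),noitemsep]
\item There is $u^*\in\Sigma$ with positive coordinates such that $f(u^*)=0$ and all eigenvalues of $Df(u^*):V\to V$ have negative real part.
\item There are $\delta_0,\ell>0$ such that $u(t,x)\to u^*$ as $t\to\infty$, uniformly for $x$ in compact sets and over all solutions with $|u(0,\cdot)-u^*|\le\delta_0$ on $[0,\ell)^d$.
\item Let $\mathcal V=\{\be_a-\be_b:a,b\in S\}$. Join $v,v'\in\mathcal V$ if $v'-v=\pm(\bn(\sigma')-\bn(\sigma))$ for some pair with $c(\sigma,\sigma')>0$. This graph is connected.
\end{enumerate}
\end{assumption}

Condition (A2) is a spreading hypothesis of the kind used in \cite{DN} to prove existence. Condition (A3) excludes conservation laws such as parity. If every reaction changes a single site, it follows from (A1). Indeed the increments of the reactions must then span $V$, so the possible changes $a\to b$ connect $S$.

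Let $\CC$ be the set of configurations in which every state occupies infinitely many sites. Let $\CE$ be the event that every finite pattern is seen somewhere at some integer time.

\begin{theorem}\label{main}
Under Assumption~\ref{ass}, there is $\eps_0>0$ such that the following holds for each $\eps<\eps_0$. There is exactly one stationary distribution $\nu$ with $\nu(\CC)=1$. It is translation invariant, and for every initial configuration $\eta$ and every local function $F$,
\begin{equation}\label{conv}
\lim_{t\to\infty}\E_\eta[F(\eta_t)\one_\CE]=\Pb_\eta(\CE)\,\nu(F).
\end{equation}
\end{theorem}

Uniqueness holds among all stationary distributions carried by $\CC$, whether translation invariant or not.

We give three applications. When $S=\{0,1\}$ we identify $u$ with the density of $1$'s. In the \emph{sexual reproduction model}, each site has $n\ge2$ neighbours. A particle dies at rate $1$, and a vacant site with $k$ occupied neighbours becomes occupied at rate $\beta k(k-1)/(n(n-1))$. Thus $f(u)=-u+\beta u^2(1-u)$. The critical value of $\beta$ tends to $4.5$ as $\eps\to0$ \cite{DN}.

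\begin{corollary}\label{sex}
Let $d\ge1$ and $\beta>4.5$. For small $\eps$, the sexual reproduction model started from any $\eta$ converges in law to
\[
\Pb_\eta(\mathcal B)\,\nu+(1-\Pb_\eta(\mathcal B))\,\delta_\emptyset,
\]
where $\mathcal B$ is the event that births occur at arbitrarily large times. In particular, every stationary distribution is a mixture of $\nu$ and $\delta_\emptyset$.
\end{corollary}

For a finite initial population, $\mathcal B$ is almost surely the event of survival.

\begin{corollary}\label{spin}
Consider a spin flip system on $\{0,1\}^{\Z^d}$ with positive, translation invariant, finite range rates. Suppose that $u\mapsto\int_0^uf$ has a unique maximizer $u^*$ on $[0,1]$ and that $f'(u^*)<0$. Then the stirred system is ergodic for small $\eps$.
\end{corollary}

Here $f$ may have other stable zeros. The last application concerns convex Lyapunov functions, which are the tool used in \cite{Dur02} to prove existence.

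\begin{corollary}\label{lyap}
Assume (A1) and (A3). Let $\phi$ be a convex $C^2$ function on the interior of $\Sigma$ such that $\phi(u^*)=0$ and $\phi(u)\le C(1+\sum_a|\log u_a|)$. Suppose that $\phi$ and $-\nabla\phi\cdot f$ are bounded below by a positive constant outside each neighbourhood of $u^*$. Then the conclusions of Theorem~\ref{main} hold.
\end{corollary}

Two features distinguish our setting from that of \cite{Lem}. First, on an infinite lattice the resident population is always far from equilibrium somewhere, so no exit time estimate is available. We bound instead the fraction of time that a path spends in such regions. Second, the descendants of our mutant carry signs. Without attractiveness, the number of sites at which two copies differ can grow exponentially although $u^*$ is stable, because stability comes from cancellations. We therefore follow the discrete gradient of $P_tF$. We show that it hardly changes when the configuration is modified near the mutant, and this closes the equation for the gradient.

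Section~\ref{s:hydro} gives the form of the macroscopic limit that we need. Section~\ref{s:memory} shows that local perturbations are invisible in total variation. Section~\ref{s:resident} controls the resident population, and Section~\ref{s:mutant} the mutant. Theorem~\ref{main} is proved in Section~\ref{s:proof} and the corollaries in Section~\ref{s:ex}.

\section{The macroscopic limit seen from a moving site}\label{s:hydro}

This section applies to any stirred system. A sequence of configurations indexed by $\eps\to0$ \emph{has profile} $u_0$ if $\langle\eta,\varphi\rangle\to\int\varphi u_0$ for all $\varphi\in C_c(\R^d)$. Every sequence has a subsequence with a profile. We use this repeatedly, after recentring, to obtain statements uniform in the initial configuration.

A \emph{tracer} is an adapted path $Y$ which follows the stirring, except that it may jump inside a window containing it when that window has a reaction mark. For each $a>0$ and all $\eps\le1$,
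\begin{equation}\label{disp}
\E\sup_{s\le t}e^{a\eps|Y_s-Y_0|}\le C_ae^{C_at},
\end{equation}
and $\eps(Y-Y_0)$ converges in law to a Brownian motion.

\begin{proposition}\label{hydro}
Let the initial configurations be deterministic with profile $u_0$, and let $u$ solve \eqref{pde} from $u_0$. For every $t>0$, the following convergences hold in probability.
\begin{enumerate}[label=(\roman*),noitemsep]
\item $\sup_{s\le t}|\langle\eta_s,\varphi\rangle-\int\varphi u(s)|\to0$ if $\varphi\in C_c(\R^d)$ or $\varphi$ is the indicator of a cube.
\item If $Y$ is a tracer with $Y_0=0$ and $\psi$ is a local function which does not depend on the site $0$, then
\[
\sup_{t'\le t}\Big|\int_0^{t'}\big[\psi(\theta_{Y_s}\eta_s)-\bar\psi(u(s,\eps Y_s))\big]ds\Big|\to0.
\]
\end{enumerate}
\end{proposition}

Part (i) is a version of the classical limit of \cite{DFL,DN}. Both parts follow from a correlation estimate of a standard type, see \cite{FPSV}.

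\begin{lemma}\label{corr}
Let $Z_0,\dots,Z_k$ be lines of the rate one stirring, started from distinct sites $y_0,\dots,y_k$. Let $\phi_i:\Z^d\to[0,1]$. For $r\in\{1,\infty\}$ and $\tau\ge2$, the $\ell^r$ norm of
\[
y\mapsto\E\prod_i\phi_i(y+Z_i(\tau))-\prod_iq_\tau\phi_i(y+y_i)
\]
is at most $C_k\tau^{-1/2}\log\tau\,\|\phi_0\|_r$.
\end{lemma}

\begin{proof}
Put $\phi_i^s=q_s\phi_i$. On the function $\prod_i\phi^s_i(x_i)$, the stirring generator minus the generator of independent walks equals
\[
-\sum_{i<j:\,|x_i-x_j|=1}(\phi^s_i(x_j)-\phi^s_i(x_i))(\phi^s_j(x_j)-\phi^s_j(x_i))\prod_{l\ne i,j}\phi^s_l(x_l).
\]
Discrete gradients of $q_s\phi$ have $\ell^r$ norm at most $C(1+s)^{-1/2}\|\phi\|_r$. The difference $Z_i-Z_j$ is a symmetric chain on an infinite connected graph with rates at least one. By the Nash inequality its transition probabilities at time $s$ are at most $C(1+s)^{-1/2}$. Duhamel's formula now bounds the norm by
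\[
C_k\|\phi_0\|_r\int_0^\tau(1+s)^{-1/2}(1+\tau-s)^{-1}ds.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{hydro}]
Fix $h>0$ and set $U_s(x)=\sum_yq_{h/\eps^2}(x,y)\be_{\eta_s(y)}$. Given the stirring, a fixed number of stirring lines meet a reaction mark during a time $h$ with probability $O(h)$. We trace the lines backwards and apply Lemma~\ref{corr} to products of indicators, first with $r=\infty$, then with $r=1$ and $\phi_0=\one_{\{Y_s\}}$. This gives
\begin{align}
\E[\psi(\theta_x\eta_{s+h})\mid\mathcal F_s]&=\bar\psi(U_s(x))+O(h)+o(1),\label{le1}\\
\E[\psi(\theta_{Y_{s+h}}\eta_{s+h})\mid\mathcal F_s]&=\sum_yq_{h/\eps^2}(Y_s,y)\,\bar\psi(U_s(y))+O(h)+o(1).\label{le2}
\end{align}
The errors are uniform, and $o(1)$ refers to $\eps\to0$ with $h$ fixed. Formula \eqref{le1} holds for all local $\psi$, and \eqref{le2} for $\psi$ as in (ii). Moreover, for a bounded adapted process $(H_s)$,
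\begin{equation}\label{lag}
\E\Big|\int_0^{t-h}\big(H_{s+h}-\E[H_{s+h}\mid\mathcal F_s]\big)ds\Big|^2\le Cht,
\end{equation}
since the integrands at times more than $h$ apart are orthogonal.

For $\varphi\in C_c^\infty$,
\[
\langle\eta_t,\varphi\rangle=\langle\eta_0,\varphi\rangle+\int_0^t\Big(\langle\eta_s,\Delta\varphi\rangle+\eps^d\sum_x\varphi(\eps x)D(\theta_x\eta_s)\Big)ds+O(\eps)+m_t,
\]
where $m$ is a martingale with variance $O(\eps^d)$. Hence the empirical measures are tight, and each limit point is a weakly continuous path of $\Sigma$-valued functions $u(s)$. By \eqref{le1} and \eqref{lag}, we may replace $D(\theta_x\eta_s)$ by $f(U_s(x))$ with an error $O(\sqrt h)+o(1)$ in $L^1$. By the local central limit theorem, $U_s$ converges locally uniformly to $e^{h\Delta}u(s)$ along the subsequence. Letting $h\to0$ shows that $u$ is a bounded weak solution of \eqref{pde}, and (i) follows from uniqueness.

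For (ii), use \eqref{le2} and \eqref{lag}, then (i), and let $h\to0$, using the continuity of $u$ at positive times. This gives convergence for each $t'$. It is uniform in $t'$ because the integrand is bounded.
\end{proof}

\section{Loss of memory of local perturbations}\label{s:memory}

We mark the position of the mutant by a new symbol $\star$. A \emph{tagged configuration} is an element $\zeta$ of $(S\cup\{\star\})^{\Z^d}$ with exactly one star, at a site $X(\zeta)$. Let $K=\CN-\CN$, and let $\CM(\zeta)$ be the set of tagged configurations equal to $\zeta$ outside $X(\zeta)+K$. It contains $\zeta$, and its cardinality $\kappa$ is constant.

\begin{definition}
The tagged process $(\zeta_t)$ is stirred at rate $\eps^{-2}$, performs the usual reactions in all windows which do not contain the star, and jumps from $\zeta$ to each $\zeta'\in\CM(\zeta)$ at rate one. We call these last jumps resamplings, and $N_t$ is their number up to time $t$. The generator and semigroup are $\tL$ and $\tP_t$, and $X_t=X(\zeta_t)$.
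\end{definition}

Thus $N$ is a Poisson process of rate $\kappa$. The tagged process is a stirred system with window $K$, and its reaction term is $f$ when the density of stars is zero. Proposition~\ref{hydro} applies to it with the same equation \eqref{pde}, and $X$ is a tracer.

Say that $\zeta$ is \emph{$r$-rich at $y$} if each $a\in S$ occupies at least $\eps^{-d}/r$ sites within distance $r/\eps$ of $y$. By Proposition~\ref{hydro}(i), \eqref{pos} and \eqref{disp}, richness persists in the following sense.
\begin{itemize}
\item[(R)] Given $r,t,\alpha>0$, there is $r'$ such that, for small $\eps$, if $Y$ is a tracer and $\zeta_0$ is $r$-rich at $Y_0$, then with probability at least $1-\alpha$, $\zeta_s$ is $r'$-rich at $Y_s$ for all $s\le t$.
\end{itemize}

\begin{proposition}\label{invisible}
Assume (A3), and let
\[
\beta_h(\zeta)=\max_{\zeta'\in\CM(\zeta)}\TV{\tP_h(\zeta',\cdot)-\tP_h(\zeta,\cdot)}.
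\]
For all $h,r>0$, $\beta_h(\zeta)\to0$ as $\eps\to0$, uniformly over the $\zeta$ which are $r$-rich at $X(\zeta)$.
\end{proposition}

The distance here is between laws of the whole infinite configuration. One passes from $\zeta$ to $\zeta'\in\CM(\zeta)$ by a bounded number of exchanges and of changes at single untagged sites. The proposition therefore follows from the next two lemmas.

\begin{lemma}\label{swap}
For any stirred system and any $h>0$,
\[
\lim_{\eps\to0}\ \sup_{\eta,e}\TV{P_h(\eta^e,\cdot)-P_h(\eta,\cdot)}=0.
\]
\end{lemma}

\begin{lemma}\label{flip}
Assume (A3). For all $h,r>0$, $\TV{\tP_h(\zeta',\cdot)-\tP_h(\zeta,\cdot)}\to0$ as $\eps\to0$, uniformly over the tagged configurations $\zeta,\zeta'$ which differ at one site $y$ only and are $r$-rich at $y$.
\end{lemma}

When $d\ge3$ the two exchanged particles may never meet again, so the obvious coupling does not prove Lemma~\ref{swap}. We adapt the entropy argument for random walks on groups \cite{KV,BDKY}, using entropy per site.

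\begin{proof}[Proof of Lemma~\ref{swap}]
Consider first the rate one stirring on $[0,t]$, with $t\ge2$, and a cube $\Lambda$. A \emph{boundary mark} is a mark on an edge with exactly one end in $\Lambda$. Let $\mathcal G$ be the $\sigma$-field generated by these marks and let $b$ be their number.

Fix $s\in[0,t]$. A piece of stirring line in $\Lambda\times[s,t]$ begins at a site of $\Lambda$ at time $s$ or at a boundary mark. It ends at a boundary mark or at a site of $\Lambda$ at time $t$. Let $\Pi_s$ be the resulting bijection from beginnings to ends, and $\mu_s$ its law given $\mathcal G$.

Given $\mathcal G$, and as $s$ decreases from $t$, $\Pi_s$ is a finite Markov chain with a deterministic initial value. For each edge $e\subset\Lambda$ it jumps from $\pi$ to $\pi\tau_e$ at rate one, where $\tau_e$ is the transposition of the ends of $e$. At a boundary mark it undergoes a deterministic injective map, which preserves entropy. Between boundary marks its entropy grows at rate
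\[
\sum_{e\subset\Lambda}\sum_\pi\mu_s(\pi)\log\frac{\mu_s(\pi)}{\mu_s(\pi\tau_e)}.
\]
Write $\mu_s^e$ for the conditional law of $\Pi_s\tau_e$ and $\mathrm{Ent}$ for Shannon entropy. Pinsker's inequality gives
\begin{equation}\label{ent}
2\int_0^t\sum_{e\subset\Lambda}\E\TV{\mu_s^e-\mu_s}^2\,ds\le\mathrm{Ent}(\Pi_0\mid\mathcal G).
\end{equation}
The bijection $\Pi_0$ is determined by the image and preimage of each boundary mark, together with the displacements over $[0,t]$ of the lines started in $\Lambda$. Each displacement has entropy at most $C\log t$. Hence
\[
\mathrm{Ent}(\Pi_0\mid\mathcal G)\le C|\Lambda|\log t+2\E[b\log(|\Lambda|+b)].
\]
The variable $b$ is Poisson with mean $O(t|\Lambda|^{1-1/d})$. We take $\Lambda$ so large that the last term is at most $|\Lambda|$. By \eqref{ent}, there are $s<t$ and, in each coordinate direction, an edge $e\subset\Lambda$ such that
\[
\E\TV{\mu^e_s-\mu_s}\le C\sqrt{(\log t)/t}.
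\]

Now run the stirred system for a time $\eps^2(t-s)$. Condition on all marks except the stirring marks inside $\Lambda$. With probability $1-O(\eps^2t|\Lambda|)$, no window meeting $\Lambda$ has a reaction mark. On this event, by induction over the boundary marks, the final configuration is a function of $\eta$ and of the bijection $\Pi$. Replacing $\eta$ by $\eta^e$ has the same effect as replacing $\Pi$ by $\Pi\tau_e$. The two final laws are thus at distance at most $C\sqrt{(\log t)/t}+O(\eps^2t|\Lambda|)$, whatever $\eta$ is.

This distance does not increase afterwards, and the bound extends to all edges by translation invariance. Let $\eps\to0$ and then $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{flip}]
We use induction on the distance from $v=\be_{\zeta'(y)}-\be_{\zeta(y)}$ to $0$ in the graph of (A3), for all $h$ and $r$ at once. There is nothing to prove if $v=0$. Otherwise, exchanging $\zeta$ and $\zeta'$ if necessary, there is a reaction with rate $c=c(\sigma,\sigma')>0$ such that $v'=v+\bn(\sigma')-\bn(\sigma)$ lies in $\mathcal V$ and is closer to $0$. We may assume that $y=0$ and that the initial configurations have a profile.

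Fix $h'\le h/2$, $\vartheta>0$ and an integer $R$. Run the two processes with the same marks, and let $Y$ be the stirring line from $0$. Call a window $z+\CN$ \emph{available} if $|z-Y_s|\le R$, it does not contain $Y_s$, and it shows $\sigma$ in $\zeta'_s$. Let $w_s$ be the number of available windows and $I_s=c\int_0^sw_{s'}ds'$.

We modify the second process during $[0,h']$. An extra reaction $\sigma\to\sigma'$ occurs at rate $\vartheta c$ in each available window, until the time $\tau$ of the first one. Set $\tau=\infty$ if there is none.

This modification is hard to detect. Let $J_s$ count the reactions $\sigma\to\sigma'$ in available windows. Record the stirring marks and the transitions of the second process, but not which reaction is the extra one. Summing over the possible choices, the modified law has density
\[
e^{-\vartheta I_{h'}}+\vartheta\int_0^{h'}e^{-\vartheta I_s}dJ_s=1+\vartheta\int_0^{h'}e^{-\vartheta I_s}(dJ_s-dI_s)
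\]
with respect to the original law. The variance of this density is $\vartheta^2\E\int_0^{h'}e^{-2\vartheta I_s}dI_s\le\vartheta/2$. So the two laws are at distance at most $\sqrt\vartheta$.

Next, $\Pb(\tau>h')=\E e^{-\vartheta I_{h'}}$, where the expectation is under the original law. By Proposition~\ref{hydro}(ii), $I_{h'}$ is asymptotic in probability to
\[
c\,n_R\int_0^{h'}\prod_{x\in\CN}u_{\sigma(x)}(s,\eps Y_s)\,ds,
\]
where $n_R\to\infty$ as $R\to\infty$. By richness and \eqref{pos}, each $u_a$ is bounded below on compact subsets of $(0,\infty)\times\R^d$, uniformly in the profile. With \eqref{disp}, this shows that $\limsup_{\eps\to0}\Pb(\tau>h')\to0$ as $R\to\infty$.

With probability $1-O(h')$, no reaction mark meets $Y$ before $h'$. If this holds and $\tau\le h'$, then $\zeta_\tau$ and $\zeta'_\tau$ agree outside a cube of side $O(R)$ around $Y_\tau$, and their counts in the cube differ by $v'$. A bounded number of exchanges, depending on $R$, turns $\zeta'_\tau$ into a configuration which differs from $\zeta_\tau$ at no more than one site, with difference $v'$.

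A time at least $h/2$ remains. The strong Markov property, Lemma~\ref{swap}, (R) and the induction hypothesis give
\[
\limsup_{\eps\to0}\TV{\tP_h(\zeta',\cdot)-\tP_h(\zeta,\cdot)}\le\sqrt\vartheta+Ch'+\limsup_{\eps\to0}\Pb(\tau>h').
\]
Let $R\to\infty$, and then $\vartheta,h'\to0$.
\end{proof}

\section{Persistence near the stationary state}\label{s:resident}

From now on Assumption~\ref{ass} holds.

\subsection{Stability of the macroscopic equation}

By (A1) and Lyapunov's theorem, we can choose a scalar product on $V$ and $\lambda,\delta>0$ such that
\begin{equation}\label{diss}
(v,Df(u)v)\le-\lambda|v|^2\qquad\text{for }v\in V,\ |u-u^*|\le2\delta.
\end{equation}
We use this norm on $V$ and the dual norm on $V^*$. We take $\delta$ so small that this ball lies in the interior of $\Sigma$ and that (A2) holds with $\delta$ in place of $\delta_0$. By the maximum principle for $|u-u^*|^2$, a solution which starts within $\delta$ of $u^*$ everywhere remains so.

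Divide $\R^d$ into \emph{blocks} $\ell z+[0,\ell)^d$, $z\in\Z^d$, and divide each block into cubic \emph{cells} of side $\rho$. Suppose that two initial data have the same averages on all cells within distance $r$ of $x$. Then the solutions satisfy
\begin{equation}\label{cont}
|u(t,x)-\tilde u(t,x)|\le C_T(\rho+e^{-r})\qquad\text{for }1\le t\le2T.
\end{equation}
Indeed, replacing an initial datum by its cell averages changes its heat evolution by at most $C\rho/\sqrt t$. By Gronwall's lemma it changes the solution by at most $C_T\rho/\sqrt t$. The distant cells are handled by
\begin{equation}\label{far}
|u(t)-\tilde u(t)|\le e^{Ct}e^{t\Delta}|u(0)-\tilde u(0)|.
\end{equation}

We always take $T\ge2$ so large that the solutions in (A2) are within $\delta/4$ of $u^*$ on $[T,\infty)\times[-\ell,2\ell]^d$. We then take $\rho$ so small that $C_T\rho\le\delta/4$ in \eqref{cont}.

\subsection{Comparison with oriented percolation}

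A site $x$ belongs to a cell or block if $\eps x$ does. A block is \emph{good} if in each of its cells the vector of empirical frequencies is within $\delta$ of $u^*$. For this purpose the star counts as a fixed element of $S$.

Given open and closed sites $(z,k)\in\Z^d\times\mathbb N$ and a set $A\subset\Z^d$, put $\xi^A_0=A$ and
\[
\xi^A_{k+1}=\{z':\ |z'-z|_\infty\le1\text{ for some }z\in\xi_k^A\text{ with }(z,k)\text{ open}\}.
\]
We say that $z$ is \emph{wet} at time $k$ if $z\in\xi_k^{\Z^d}$, and \emph{dry} otherwise. The first lemma is the usual block construction \cite{DN,Dur95}. The second is a contour estimate, which takes the place of the exit time bound of \cite{Lem}.

\begin{lemma}\label{block}
Let $p>0$. For small $\eps$, the following holds for the original process and for the tagged process. Let $0=t_0<t_1<\cdots$ with $t_{k+1}-t_k\in[T,2T]$, and let $A$ be the set of good blocks at time $0$. The process can be coupled with a percolation, independent of the initial state, whose sites are closed independently with probability $p$, so that all blocks of $\xi_k^A$ are good at time $t_k$.
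\end{lemma}

\begin{lemma}\label{contour}
Suppose that sites are closed independently, with probabilities at most $p\le1/8$. For all $k_0\ge0$, $\alpha>0$ and $z_0,\dots,z_{n-1}\in\Z^d$,
\[
\Pb\big(\#\{k<n:\ z_k\text{ is dry at time }k_0+k\}\ge\alpha n\big)\le2^n(8p)^{\alpha n}.
\]
Moreover, $m$ given consecutive sites of the first axis are all dry at a given time with probability at most $m2^{-m}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{block}]
Fix an initial configuration, a good block $z$ and $t\in[T,2T]$. Recentre at this block. By Proposition~\ref{hydro}(i) and the choice of $T$ and $\rho$, with probability tending to one, all cells of the $3^d$ blocks around $z$ have frequencies within $3\delta/4$ of $u^*$ at time $t$.

We make this event local. Let $\Lambda=\{x:|\eps x|\le R_1\}$. Sites outside $\Lambda$ are always \emph{contaminated}, and sites inside are initially not. Contamination moves with the stirring, and a reaction mark on a window with a contaminated site contaminates the window. The contaminated set and the states of all other sites are determined by the marks which meet $\Lambda$.

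Let $\varphi(x)$ be $e^{-\sqrt{1+|x|^2}}$, smoothly cut off between the radii $R_1-2$ and $R_1-1$. Let $H_s$ be the sum of $\eps^d\varphi(\eps x)$ over contaminated sites. Then $H_0=0$. The drift of $H$ is at most $CH_s+Ce^{-R_1/2}+O(\eps)$, with $C$ independent of $R_1$, and its martingale part has variance $O(\eps^d)$. By Gronwall's lemma, $H_t\le C_Te^{-R_1/2}$ with probability tending to one.

Let $E_z$ be the event that the $3^d$ blocks around $z$ are good at time $t$ whatever the states of the contaminated sites. For a fixed large $R_1$, we have shown that $\Pb(E_z)\to1$, uniformly in $z$, $t$ and the initial configuration. If $z$ is not good, let $E_z$ be the sure event.

These events have a range of dependence which does not depend on $\eps$. By \cite{LSS}, a field with a given range of dependence and marginals close enough to one dominates independent variables of mean $1-p$. Apply this at each step, conditionally on the past.
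\end{proof}

\begin{proof}[Proof of Lemma~\ref{contour}]
Allow only the steps which keep the last $d-1$ coordinates fixed. This can only add dry sites, and makes each line evolve separately. A \emph{hole} is a maximal interval of dry sites on a line. Holes are almost surely finite.

If $I$ is a hole at time $k$, then $I$ extended by one site at each end is a maximal interval of sites which are dry or closed at time $k-1$. This interval consists of holes at time $k-1$, separated by wet closed sites. Record these closed sites, and repeat the operation for each of these holes. It stops by time $0$. We call the result the \emph{history} $\CH$ of $I$.

The recorded closed sites are distinct. Let $|\CH|$ be their number, so that a given history occurs with probability at most $p^{|\CH|}$. Adding up lengths shows that $|\CH|$ equals $|I|$ plus twice the number of holes in $\CH$. If these holes occur at times $k,\dots,k-j+1$, we say that $\CH$ has depth $j$. Then $j\le|\CH|$, and the closed sites lie at times $k-1,\dots,k-j$.

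Let $W_j(m)$ be the sum of $8^{-|\CH|}$ over the possible histories of depth at most $j$ of a given interval of length $m$. Let $w_j=\sum_{m\ge1}2^mW_j(m)$, so that $w_0=0$. An extended interval with $i$ recorded sites contains $i+1$ possibly empty holes. Hence
\[
4w_{j+1}\le\sum_{i\ge0}(2/8)^i(1+w_j)^{i+1},
\]
and $w_j\le1$ for all $j$ by induction. With $W=\lim_jW_j$, we obtain $\sum_{m'\ge m}m'W(m')\le m2^{-m}$. This proves the second assertion. It also shows that the histories of holes containing a given site at a given time have total weight at most one.

For the first assertion, call $k$ dry if $z_k$ is dry at time $k_0+k$. Let $k_1$ be the last dry index, $\CH_1$ the history of the corresponding hole and $j_1$ its depth. Let $k_2$ be the last dry index not exceeding $k_1-j_1$, and so on. The histories $\CH_i$ use disjoint sets of closed sites, and the number of dry indices is at most $\sum_ij_i\le\sum_i|\CH_i|$. There are at most $2^n$ choices of $\{k_i\}$. When $\sum_i|\CH_i|\ge\alpha n$,
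\[
\prod_ip^{|\CH_i|}\le(8p)^{\alpha n}\prod_i8^{-|\CH_i|}.
\]
Summing over the histories gives the bound.
\end{proof}

\section{Influence of a single mutant}\label{s:mutant}

Fix a local function $F$. For a tagged configuration $\zeta$, let $\zeta^a$ be obtained by writing $a$ in place of the star. The influence of the tagged site is the linear form $g_t(\zeta)\in V^*$ defined by
\[
g_t(\zeta)v=\sum_{a\in S}v_a\,P_tF(\zeta^a).
\]
Note that $|g_t|\le C\|F\|_\infty$. We say that $\zeta$ is \emph{protected} if all blocks within $\ell^\infty$ distance $R$ of the block of $X(\zeta)$ are good.

\begin{proposition}\label{contract}
There are constants $C_0,C_1$, independent of $T$, with the following property. Given $T$ and $\rho$ as in Section~\ref{s:resident}, there is $R$ such that, for small $\eps$ and all $F$, $t$ and $\zeta$,
\[
|g_{t+T}(\zeta)|^2\le\gamma(\zeta)\,\E_\zeta\big[(1+N_T)|g_t(\zeta_T)|^2\big],
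\]
where $\gamma(\zeta)=\gamma_0:=C_0e^{-2\lambda T}$ if $\zeta$ is protected, and $\gamma(\zeta)=\gamma_1:=e^{C_1T}$ otherwise.
\end{proposition}

We first derive an equation for $g_t$. Define
\begin{align*}
\Gamma_t(\zeta)&=\sum_{\zeta'\in\CM(\zeta)}|g_t(\zeta')-g_t(\zeta)|^2,\\
A(\zeta)v&=\sum_av_a\sum_{z:\,X(\zeta)\in z+\CN}D(\theta_z\zeta^a),\qquad v\in V.
\end{align*}
The linear map $A(\zeta):V\to V$ is a local function of the sites around the star. Differentiating $f(u)=\sum_\sigma D(\sigma)\prod_yu_{\sigma(y)}$ shows that
\begin{equation}\label{meanA}
\bar A(u)=Df(u).
\end{equation}

\begin{lemma}\label{grad}
We have
\begin{equation}\label{eqg}
\partial_tg_t=\tL g_t+g_tA+r_t,\qquad|r_t|\le C\sqrt{\Gamma_t}.
\end{equation}
Moreover, for $s,t\ge0$ and $0<h\le1$,
\begin{align}
&|g_{t+s}|^2+\frac12\int_0^s\tP_{s'}\Gamma_{t+s-s'}\,ds'\le e^{C_1s}\tP_s|g_t|^2,\label{BE}\\
&\Gamma_{t+h}(\zeta)\le C(h+\beta_h(\zeta))\sum_{\zeta'\in\CM(\zeta)}\tP_h|g_t|^2(\zeta').\label{smooth}
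\end{align}
\end{lemma}

\begin{proof}
The oscillations of $P_tF$ in the individual coordinates are summable, locally uniformly in $t$, and $\partial_tP_tF=LP_tF$ \cite[Theorem~I.3.9]{Lig}. Thus all sums below converge absolutely, and Dynkin's formula applies to $g$ and to $|g|^2$.

Exchanges, and reactions whose window avoids the star, contribute in the same way to $\sum_av_aLP_tF(\zeta^a)$ and to $\tL g_t(\zeta)v$. Resamplings contribute $O(\sqrt{\Gamma_t})$ to $\tL g_t$. It remains to treat the reactions of $\zeta^a$ whose window contains $X(\zeta)$.

Let $\eta',\eta''\in S^{\Z^d}$ agree with $\zeta$ outside $B=X(\zeta)+K$. Pass from one to the other one site at a time. Each increment of $P_tF$ has the form $g_t(\zeta')(\be_a-\be_b)$ with $\zeta'\in\CM(\zeta)$. Therefore
\[
P_tF(\eta')-P_tF(\eta'')=g_t(\zeta)\big(\bn(\eta'|_B)-\bn(\eta''|_B)\big)+O\big(\sqrt{\Gamma_t(\zeta)}\big).
\]
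Summing over the remaining reactions gives \eqref{eqg}.

The next computation is that of Bakry and \'Emery \cite{BE}. Resamplings have rate one, so $\tL|g_t|^2-2(g_t,\tL g_t)\ge\Gamma_t$. With \eqref{eqg},
\[
(\tL-\partial_t)|g_t|^2\ge\Gamma_t-C|g_t|\big(|g_t|+\sqrt{\Gamma_t}\big)\ge\tfrac12\Gamma_t-C_1|g_t|^2.
\]
Integrating the derivative of $s'\mapsto e^{C_1s'}\tP_{s'}|g_{t+s-s'}|^2$ yields \eqref{BE}.

By Duhamel's formula, the Cauchy--Schwarz inequality and \eqref{BE},
\[
|g_{t+h}-\tP_hg_t|^2\le Ch\int_0^h\tP_s\big(|g_{t+h-s}|^2+\Gamma_{t+h-s}\big)ds\le Ch\,\tP_h|g_t|^2.
\]
For $\zeta'\in\CM(\zeta)$, the Cauchy--Schwarz inequality for the measure $|\tP_h(\zeta',\cdot)-\tP_h(\zeta,\cdot)|$ gives
\[
|\tP_hg_t(\zeta')-\tP_hg_t(\zeta)|^2\le2\beta_h(\zeta)\big(\tP_h|g_t|^2(\zeta')+\tP_h|g_t|^2(\zeta)\big).
\]
These two bounds imply \eqref{smooth}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{contract}]
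The unprotected case follows from \eqref{BE}. Let $\zeta$ be protected and put $\mathcal Q=\E_\zeta[(1+N_T)|g_t(\zeta_T)|^2]$. Let $M_s$ solve $\dot M_s=A(\zeta_s)M_s$ with $M_0=\mathrm{Id}$, so that $\|M_s\|\le e^{Cs}$. By \eqref{eqg},
\begin{equation}\label{FK}
g_{t+T}(\zeta)=\E_\zeta[g_t(\zeta_T)M_T]+\int_0^T\E_\zeta[r_{t+T-s}(\zeta_s)M_s]\,ds.
\end{equation}

\emph{First term.} Take a sequence of protected configurations, recentred at the star, which has a profile. Let $u$ be the corresponding solution, and let $\bar M$ solve
\[
\frac d{ds}\bar M_s=Df(u(s,\eps X_s))\bar M_s,\qquad\bar M_0=\mathrm{Id}.
\]
By \eqref{meanA} and Proposition~\ref{hydro}(ii), the time integral of the difference of the two coefficients tends to $0$ in probability, uniformly on $[0,T]$. An integration by parts and Gronwall's lemma give $M_T-\bar M_T\to0$ in probability.

Compare $u$ with the solution which starts from the cell averages of $u(0)$ on the protecting blocks and from $u^*$ elsewhere. That solution stays within $\delta$ of $u^*$. By \eqref{cont}, for large $R$ we have $|u(s,x)-u^*|\le2\delta$ when $1\le s\le T$ and $|x|\le R\ell/2$. If $\eps X$ stays in this ball, \eqref{diss} gives $\|\bar M_T\|\le e^Ce^{-\lambda(T-1)}$.

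By \eqref{disp}, we can choose $R$ so large that the complementary event contributes at most $e^{-2\lambda T}$ to $\E\|\bar M_T\|^2$. So for small $\eps$, uniformly over protected $\zeta$,
\[
\E_\zeta\|M_T\|^2\le Ce^{-2\lambda T},
\]
with $C$ independent of $T$. The first term of \eqref{FK} is at most $Ce^{-\lambda T}\sqrt{\mathcal Q}$.

\emph{Second term.} It is at most $C_T\int_0^T\E_\zeta\sqrt{\Gamma_{t+T-s}(\zeta_s)}\,ds$. By \eqref{BE} and the Cauchy--Schwarz inequality, the interval $[T-h,T]$ contributes at most $C_T\sqrt{h\mathcal Q}$. For $s\le T-h$, \eqref{smooth} and \eqref{BE} give
\[
\Gamma_{t+T-s}(\zeta_s)\le C_T(h+\beta_h(\zeta_s))\sum_{\zeta'\in\CM(\zeta_s)}\tP_{T-s}|g_t|^2(\zeta').
\]
The compensation formula for the resamplings reads
\[
\int_0^T\E_\zeta\sum_{\zeta'\in\CM(\zeta_s)}\tP_{T-s}|g_t|^2(\zeta')\,ds=\E_\zeta[N_T|g_t(\zeta_T)|^2].
\]
By the Cauchy--Schwarz inequality again, the second term of \eqref{FK} is at most
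\[
C_T\Big(h+\int_0^T\E_\zeta\beta_h(\zeta_s)\,ds\Big)^{1/2}\sqrt{\mathcal Q}.
\]
Protected configurations are $r$-rich at the star for a fixed $r$. By (R) and Proposition~\ref{invisible}, the integral tends to $0$ as $\eps\to0$, uniformly over them. Choosing $h$ small and then $\eps$ small makes the last expression at most $e^{-\lambda T}\sqrt{\mathcal Q}$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:proof}

Given $p$, call a random configuration \emph{regular} if it can be coupled with an independent percolation, with probability $p$ for a site to be closed, so that for some deterministic $k$ all blocks of $\xi_k^{\Z^d}$ are good. Adding earlier levels to the percolation shows that $k$ may be increased at will.

\begin{proposition}\label{regular}
There are $T,\rho,p,c>0$ such that, for small $\eps$, all local $F$ and all regular $\eta,\eta'$,
\[
|\E P_tF(\eta)-\E P_tF(\eta')|\le C_{F,\eps}\,e^{-ct}.
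\]
The value of $p$ may be taken arbitrarily small.
\end{proposition}

\begin{proof}
Let $b=(\E(1+N_T)^2)^{1/2}\le C(1+T)$. Choose $T$ so that $b\gamma_0\le1/4$, and then $\rho$ and $R$ as above. Choose $\alpha\in(0,1)$ with $(\gamma_1/\gamma_0)^\alpha\le2$. We fix $p$ below, and $\eps$ last.

Take $\eta$ and $\eta'$ independent, together with their percolations, with a common number $k_0$ of levels. Declare a site open if it is open in both. Blocks which are wet at time $k_0$ for this combined percolation are good in both configurations.

List the sites $x_1,x_2,\dots$ block by block. Let $\zeta^{(j)}$ have its star at $x_j$, agree with $\eta'$ at earlier sites, and agree with $\eta$ at later sites. Since $P_tF$ is continuous,
\begin{equation}\label{tele}
|P_tF(\eta)-P_tF(\eta')|\le C\sum_j|g_t(\zeta^{(j)})|.
\end{equation}

Start the tagged process from $\zeta^{(j)}$. Let $n=\lfloor t/T\rfloor$, and let $U$ be the number of $k\in\{1,\dots,n-1\}$ such that $\zeta_{kT}$ is unprotected. We iterate Proposition~\ref{contract} and apply the Cauchy--Schwarz inequality. Since $N$ has independent increments,
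\begin{equation}\label{iter}
\E|g_t(\zeta^{(j)})|^2\le C_F\,b^n\Big(\E\prod_{k<n}\gamma(\zeta_{kT})^2\Big)^{1/2}\le C_F\Big(2^{-n}+(b\gamma_1)^n\,\Pb(U\ge\alpha n)^{1/2}\Big).
\end{equation}

To bound $U$, continue the combined percolation after level $k_0$ with the one given by Lemma~\ref{block} for the tagged process. Every block which is wet at time $k_0$ is good in $\zeta^{(j)}$, except possibly the block $z_0$ of $x_j$. We therefore declare $(z_0,k_0)$ closed. This amounts to conditioning the percolation on an event of probability $p$. For $k\ge1$, every block which is wet at time $k_0+k$ is now good in $\zeta_{kT}$.

Let $z_k$ be the block of $X_{kT}$. By \eqref{disp} and the Markov property, there is $C_2$, independent of $p$ and $\eps$, such that
\[
\Pb\Big(\sum_{k<n}|z_{k+1}-z_k|>C_2n\Big)\le(2b\gamma_1)^{-2n}.
\]
If $\zeta_{kT}$ is unprotected and $k\ge1$, some block $z'_k$ within distance $R$ of $z_k$ is dry. For the other $k$, put $z'_k=z_k$. When the above sum is at most $C_2n$, the sequence $(z'_k)$ takes at most $C_3^n$ values, with $C_3$ independent of $p$ and $\eps$. Lemma~\ref{contour}, applied with $2p$, gives
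\[
\Pb(U\ge\alpha n)\le(2b\gamma_1)^{-2n}+p^{-1}(2C_3)^n(16p)^{\alpha n}.
\]
Fix $p$ so small that $2C_3(16p)^\alpha\le(2b\gamma_1)^{-2}$. Then \eqref{iter} is at most $C_F2^{-n}$, uniformly in $j$.

Finally, $g_0$ vanishes unless the star is at one of the sites on which $F$ depends. So \eqref{BE} and \eqref{disp} give $|g_t(\zeta^{(j)})|^2\le C_Fe^{Ct-\eps|x_j|}$. In \eqref{tele}, use this bound when $\eps|x_j|\ge(2C+1)t$. Use the previous bound for the other sites, whose number is polynomial in $t$.
\end{proof}

We also need two classical facts about independent oriented percolation with small $p$; see \cite{DG,BG}, and \cite{HS} for general neighbourhoods. First, if $A$ is a cube of side $m$, the probability $\mathrm{ext}(m)$ that $\xi^A$ dies out tends to $0$ as $m\to\infty$. Second, on the event that $\xi^A$ survives, almost surely $\xi_k^A$ and $\xi^{\Z^d}_k$ agree on any given finite set for all large $k$.

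\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Existence.} Fix a periodic configuration $\eta^\circ$, independent of $\eps$, whose density is within $\delta/2$ of $u^*$. For small $\eps$, all blocks of all its translates are good, so these translates are regular. By Lemma~\ref{block}, the process started from $\eta^\circ$ is regular at every time $s\ge T$. Proposition~\ref{regular} gives
\[
|P_{t+s}F(\eta^\circ)-P_tF(\eta^\circ)|\le C_{F,\eps}e^{-ct}\qquad\text{for all }s\ge T.
\]
Hence $P_t(\eta^\circ,\cdot)$ converges weakly to a stationary distribution $\nu$, and
\begin{equation}\label{rate}
|\E P_tF(\eta)-\nu(F)|\le C_{F,\eps}e^{-ct}\qquad\text{for all regular }\eta.
\end{equation}
The translates of $\eta^\circ$ have the same limit, so $\nu$ is translation invariant. By Lemma~\ref{contour}, the $\nu$-probability that none of $m$ consecutive blocks of the first axis is good is at most $m2^{-m}$. Thus there are almost surely infinitely many good blocks, and $\nu(\CC)=1$.

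\emph{Convergence from a large good cube.} Suppose that $\eta$ has a cube $A$ of $m^d$ good blocks. Fix $s$, and a finite set $B$ of blocks such that $P_sF$ varies by at most $e^{-s}$ among configurations which agree on $B$. For $t\ge T$, apply Lemma~\ref{block} with $k=\lfloor t/T\rfloor$ equal steps.

Let $\hat\eta$ be $\eta_t$ with the blocks of $\xi_k^{\Z^d}\setminus\xi_k^A$ overwritten by $\eta^\circ$. Then $\hat\eta$ is regular. It agrees with $\eta_t$ on $B$ with probability at least $1-\mathrm{ext}(m)-o(1)$ as $t\to\infty$. Apply \eqref{rate} to $\hat\eta$ at time $s$, and let $t$ and then $s$ tend to infinity. We obtain
\begin{equation}\label{seed}
\limsup_{t\to\infty}|P_tF(\eta)-\nu(F)|\le2\|F\|_\infty\,\mathrm{ext}(m).
\end{equation}

\emph{Proof of \eqref{conv}.} Let $\pi_m$ be a finite pattern which contains every pattern on a cube of side $m$. We also require it to contain a piece of $\eta^\circ$ large enough to cover a cube of $m^d$ blocks wherever it is placed. Let $\tau_m$ be the first integer time at which $\pi_m$ is seen somewhere.

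Then $\CE\subset\{\tau_m<\infty\}$ and $\Pb_\eta(\tau_m<\infty)\to\Pb_\eta(\CE)$. By the Markov property, \eqref{seed} and Fatou's lemma,
\[
\limsup_{t\to\infty}\big|\E_\eta[(F(\eta_t)-\nu(F))\one_{\{\tau_m<\infty\}}]\big|\le2\|F\|_\infty\,\mathrm{ext}(m).
\]
Letting $m\to\infty$ gives \eqref{conv}.

\emph{Uniqueness.} Let $\mu$ be stationary with $\mu(\CC)=1$. For a pattern $\pi$ on a fixed finite set, let $H(\eta)$ be the probability, starting from $\eta$, that $\eta_1$ shows $\pi$. If $\eta\in\CC$, finitely many exchanges assemble $\pi$, so $H(\eta)>0$.

By Poincar\'e recurrence, $\sum_nH(\eta_n)=\infty$ almost surely under $\Pb_\mu$. By the conditional Borel--Cantelli lemma, $\pi$ is seen at some integer time. Hence $\Pb_\mu(\CE)=1$, and \eqref{conv} gives $\mu=\nu$.
\end{proof}

\section{Examples}\label{s:ex}

It remains to check (A2) in the three applications. For two states we use a subsolution of the kind introduced in \cite{AW}.

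\begin{lemma}\label{scalar}
Let $S=\{0,1\}$. Suppose that $G(u)=\int_0^uf$ has a unique maximizer $u^*$ on $[0,1]$, with $0<u^*<1$ and $f'(u^*)<0$. Then (A1) and (A2) hold.
\end{lemma}

\begin{proof}
Only (A2) needs a proof. For small $\delta_0$ and $a=u^*-\delta_0$, we have $f>0$ on $[a,u^*)$ and $G<G(a)$ on $[0,a)$. Consider
\[
w''+kw'+f(w)=0,\qquad w(0)=a,\quad w'(0)=0.
\]
For $k=0$, conservation of $w'^2/2+G(w)$ shows that $w$ decreases and reaches $0$ with negative slope. The same is then true for a small $k>0$. Extend $w$ by $a$ on the left and by $0$ on the right.

Let $r>2(d-1)/k$ and $\underline u(t,x)=w(|x|-r-kt/2)$. Where $0<\underline u<a$,
\[
\partial_t\underline u-\Delta\underline u-f(\underline u)=\Big(\frac k2-\frac{d-1}{|x|}\Big)w'\le0.
\]
Since $f(a)>0$ and $f(0)\ge0$, $\underline u$ is a subsolution.

For large $\ell$, all solutions in (A2) therefore satisfy $u\ge u^*-\delta_0$ on a common linearly growing ball. In the same way, $u\le u^*+\delta_0$ on such a ball. Solutions which lie in $[u^*-\delta_0,u^*+\delta_0]$ everywhere converge uniformly to $u^*$. By \eqref{far}, the exterior of the ball has a vanishing effect on compact sets over any fixed time. This gives (A2).
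\end{proof}

\begin{proof}[Proof of Corollary~\ref{sex}]
Here $G(u)=u^2(-\frac12+\frac\beta3u-\frac\beta4u^2)$, which is positive at $u=2/3$ when $\beta>4.5$. Its unique maximizer is then the largest zero of $f$, which is simple. Lemma~\ref{scalar} and Theorem~\ref{main} apply.

Suppose that two particles are neighbours of a common site. A finite sequence of exchanges and births fills any given cube around them, and deaths then produce any given pattern. The probability that this pattern is seen at a later integer time is bounded below, independently of the rest of the configuration. On $\mathcal B$ such pairs exist at arbitrarily large rational times. L\'evy's zero-one law gives $\mathcal B\subset\CE$ almost surely.

By following a stirring line backwards,
\[
\Pb_\eta(\eta_t(x)=1,\text{ no birth after time }s)\le e^{-(t-s)}.
\]
So $\eta_t$ tends locally to $\emptyset$ in probability on $\mathcal B^c$. Apply \eqref{conv} to the indicator that a large cube is empty. Since $\nu(\CC)=1$, this gives $\Pb_\eta(\CE\setminus\mathcal B)=0$. The stated limit now follows from \eqref{conv}.
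\end{proof}

\begin{proof}[Proof of Corollary~\ref{spin}]
Positive rates give $f(0)>0>f(1)$, so $0<u^*<1$ and Lemma~\ref{scalar} applies. They also give $\Pb_\eta(\CE)=1$ for every $\eta$, so \eqref{conv} is ergodicity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lyap}]
Take $\ell=1$ and $\delta_0$ small. Let $u$ be a solution as in (A2) and set $H=\phi(u)$. By \eqref{pos}, $H(s,x)\le C(s+|x|^2/s)$ for $s\ge1$. Fix $a>0$. By convexity, as in \cite{Dur02},
\[
\partial_tH\le\Delta H-c\one_{\{H\ge a\}}\qquad\text{for some }c>0.
\]
Let $B$ be the Brownian motion with generator $\Delta$ started at $x$. Stop it at the first time $s$ with $H(t-s,B_s)\le a$, or at time $t-\sqrt t$ if that comes first. It\^o's formula gives
\[
H(t,x)\le a+\E\Big[\Big(C\sqrt t+\frac{C|B_{t-\sqrt t}|^2}{\sqrt t}-c(t-\sqrt t)\Big)_+\Big].
\]
The expectation tends to $0$, uniformly for $x$ in compact sets. Since $a$ is arbitrary, (A2) follows.
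\end{proof}

As an illustration, take the predator-prey model of \cite{Dur95}, which is not attractive. Sites are vacant ($0$), or hold a prey ($1$) or a predator ($2$). If $n_i$ is the fraction of neighbours in state $i$, the rates are
\[
0\to1:\ b_1n_1,\qquad1\to0:\ d_1,\qquad1\to2:\ b_2n_2,\qquad2\to0:\ d_2+d_3n_2,
\]
with positive parameters. When $b_2(1-d_1/b_1)>d_2$, there is an interior equilibrium $u^*$. The Jacobian there has negative trace and positive determinant. Let
\[
\phi(u)=\sum_{i=1}^2w_i\Big(u_i-u_i^*-u_i^*\log\frac{u_i}{u_i^*}\Big),\qquad w_1=b_2,\quad w_2=b_1+b_2.
\]
Then
\[
\nabla\phi\cdot f=-b_1b_2(u_1-u_1^*)^2-d_3(b_1+b_2)(u_2-u_2^*)^2.
\]
By Corollary~\ref{lyap}, in every dimension and for all large stirring rates, this model has exactly one stationary distribution carried by $\CC$.

\small
\begin{thebibliography}{99}

\bibitem{AW} D.G. Aronson and H.F. Weinberger. Multidimensional nonlinear diffusion arising in population genetics. \emph{Adv. Math.}, 30:33--76, 1978.

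\bibitem{BE} D. Bakry and M. \'Emery. Diffusions hypercontractives. In \emph{S\'eminaire de Probabilit\'es XIX}, Lecture Notes in Math. 1123. Springer, 1985.

\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma, and A. Yadin. Disorder, entropy and harmonic functions. \emph{Ann. Probab.}, 43:2332--2373, 2015.

\bibitem{BG} C. Bezuidenhout and G. Grimmett. The critical contact process dies out. \emph{Ann. Probab.}, 18:1462--1482, 1990.

\bibitem{BD} M. Birkner and A. Depperschmidt. Survival and complete convergence for a spatial branching system with local regulation. \emph{Ann. Appl. Probab.}, 17:1777--1807, 2007.

\bibitem{BPSV} S. Brassesco, E. Presutti, V. Sidoravicius, and M.E. Vares. Ergodicity of a Glauber + Kawasaki process with metastable states. \emph{Markov Process. Related Fields}, 6:181--203, 2000.

\bibitem{Cha} N. Champagnat. A microscopic interpretation for adaptive dynamics trait substitution sequence models. \emph{Stochastic Process. Appl.}, 116:1127--1160, 2006.

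\bibitem{CP} J.T. Cox and E.A. Perkins. A complete convergence theorem for voter model perturbations. \emph{Ann. Appl. Probab.}, 24:150--197, 2014.

\bibitem{DFL} A. De Masi, P.A. Ferrari, and J.L. Lebowitz. Reaction-diffusion equations for interacting particle systems. \emph{J. Stat. Phys.}, 44:589--644, 1986.

\bibitem{Dur92} R. Durrett. Multicolor particle systems with large threshold and range. \emph{J. Theoret. Probab.}, 5:127--152, 1992.

\bibitem{Dur95} R. Durrett. Ten lectures on particle systems. In \emph{Lectures on Probability Theory}, Lecture Notes in Math. 1608, pages 97--201. Springer, 1995.

\bibitem{Dur02} R. Durrett. Mutual invadability implies coexistence in spatial models. \emph{Mem. Amer. Math. Soc.}, 156, 2002.

\bibitem{Dur09} R. Durrett. Coexistence in stochastic spatial models. \emph{Ann. Appl. Probab.}, 19:477--496, 2009.

\bibitem{DG} R. Durrett and D. Griffeath. Contact processes in several dimensions. \emph{Z. Wahrsch. Verw. Gebiete}, 59:535--552, 1982.

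\bibitem{DM} R. Durrett and A.M. M{\o}ller. Complete convergence theorem for a competition model. \emph{Probab. Theory Related Fields}, 88:121--136, 1991.

\bibitem{DN} R. Durrett and C. Neuhauser. Particle systems and reaction-diffusion equations. \emph{Ann. Probab.}, 22:289--333, 1994.

\bibitem{FPSV} P.A. Ferrari, E. Presutti, E. Scacciatelli, and M.E. Vares. The symmetric simple exclusion process, I: Probability estimates. \emph{Stochastic Process. Appl.}, 39:89--105, 1991.

\bibitem{HS} I. Hartarsky and R. Szab\'o. Generalised oriented site percolation. \emph{Markov Process. Related Fields}, 28, 2022.

\bibitem{KV} V.A. Kaimanovich and A.M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.}, 11:457--490, 1983.

\bibitem{Lem} H. Leman. Convergence of an infinite dimensional stochastic process to a spatially structured trait substitution sequence. arXiv:1509.02022, 2015.

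\bibitem{Lig} T.M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem{LSS} T.M. Liggett, R.H. Schonmann, and A.M. Stacey. Domination by product measures. \emph{Ann. Probab.}, 25:71--95, 1997.

\end{thebibliography}
\end{document}
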